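\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\iso}{iso}
\DeclareMathOperator{\st}{st}

\begin{document}
\title{The density theorem for polyanalytic Fock spaces}
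\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the sampling theorem of Lyubarskii and Seip--Wallst\'en to polyanalytic Fock spaces. For every order $n$ there is a finite critical density $\kappa_n$ above which all separated sets are sampling, that is, give rise to invertible Toeplitz operators. We identify $\kappa_n$ with the extremal constant of a zero counting problem for polynomials and show that $\kappa_2=5$. Consequently, every Hermite function generates a Gabor frame over all separated sets of sufficiently large Beurling density, and for the first Hermite function the exact threshold is $5$. The main step is a version of Fatou's bound on attracting fixed points for antiholomorphic correspondences. It shows that a polynomial of degree $N$ in $z$ and degree $m$ in $\overline z$ has $O_m(N)$ isolated zeros. In particular, we obtain a linear bound in Wilmshurst's problem on harmonic polynomials for every fixed $m$.
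\end{abstract}

\section{Introduction}

The polyanalytic Fock space $F_n^2$ consists of the solutions of $\overline\partial^{\,n}F=0$ that are square integrable with respect to $\mathrm d\mu(z)=\pi^{-1}e^{-|z|^2}\dd z$. It is the orthogonal sum of the true polyanalytic Fock spaces $F^2_{(1)},\dots,F^2_{(n)}$. These are the first $n$ Landau levels, and also the ranges of the Gabor transforms whose windows are the Hermite functions $h_0,\dots,h_{n-1}$ \cite{Abreu}. A basic question about these spaces is how much of the theory of the analytic Fock space $F_1^2$ survives. Fulsche and Hagger \cite{FH} studied this for Toeplitz operators by means of quantum harmonic analysis. They found that the algebras of localized and band-dominated operators behave as in the analytic case, whereas the Toeplitz quantization and the Berezin transform on $F^2_{(k)}$ acquire kernels. The cause is that the reproducing kernel vanishes on circles, which no analytic function can do.

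Here we consider the invertibility of Toeplitz operators, where zero sets are again the obstacle. A set $\Lambda\subseteq\C$ is \emph{$\eta$-separated} if distinct points of $\Lambda$ have distance at least $\eta>0$, and \emph{separated} if this holds for some $\eta$. It is \emph{sampling} for $F_n^2$ if
\[
\sum_{\lambda\in\Lambda}|F(\lambda)|^2e^{-|\lambda|^2}\asymp\|F\|^2,\qquad F\in F_n^2,
\]
and similarly for $F^2_{(k)}$. This means that the Toeplitz operator with symbol $\sum_\lambda\delta_\lambda$ is bounded and invertible. We normalize the lower Beurling density by
\[
D^-(\Lambda):=\liminf_{L\to\infty}\ \inf_{a\in\C}\frac{\pi\,\#\big(\Lambda\cap(a+Q_L)\big)}{L^2},\qquad Q_L:=[-L/2,L/2]^2.
\]
By the theorems of Lyubarskii, Seip and Wallst\'en \cite{Lyu,Seip,SW}, a separated set is sampling for $F_1^2$ if and only if $D^-(\Lambda)>1$.

For $n\geq2$ there is a complete answer for lattices. Gr\"ochenig and Lyubarskii \cite{GL} proved that a lattice is sampling for $F_n^2$ if and only if its density exceeds $n$ (see \cite{Abreu} for this formulation). Faulhuber \cite{Fau} observed that this criterion already fails for finite unions of shifted lattices. General sets are known to be sampling if all their holes are small \cite{FG}, but large density does not prevent large holes. To our knowledge, it has been open for every $n\geq2$ whether any finite density is sufficient.

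The difficulty is the lack of a Jensen formula. Zeros of polyanalytic functions occur with both orientations, and the argument principle only sees the difference. This is a well-known problem even for a harmonic polynomial $p+\overline q$ with $\deg p=N>m=\deg q$. Wilmshurst \cite{Wil} showed that there are at most $N^2$ zeros and conjectured the bound $3N-2+m(m-1)$. Khavinson and \'Swi\k{a}tek \cite{KS} proved this for $m=1$ by complex dynamics, and Khavinson and Neumann \cite{KN} adapted their method to rational functions. Lee, Lerario and Lundberg \cite{LLL} disproved the general conjecture and proposed the bound $2m(N-1)+N$ instead; see also \cite{Lun} for lower bounds. Both conjectures predict linear growth in $N$. We are not aware of an earlier proof of linear growth for any $m\geq2$.

\subsection{Main results}

Let $M_n(N)$ be the largest number of isolated zeros of a function $\sum_{j=0}^{n-1}p_j(z)\overline z^{\,j}$, where the $p_j$ are polynomials of degree at most $N$. Our first main result (Theorem \ref{thm:poly}) is that
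\begin{equation}\label{eq:kappa}
\kappa_n:=\sup_{N\geq1}\frac{M_n(N)}{N+n}<\infty\qquad\text{for every }n\in\N.
\end{equation}
This includes the linear bound in Wilmshurst's problem (Corollary \ref{cor:wil}). Our second main result is that $\kappa_n$ is exactly the critical density for $F_n^2$ (Theorems \ref{thm:sampling} and \ref{thm:sharp}):
\begin{itemize}
\item[(i)] Every separated set with $D^-(\Lambda)>\kappa_n$ is sampling for $F_n^2$.
\item[(ii)] Statement (i) is false for every smaller constant.
\item[(iii)] We have $\kappa_1=1$ and $\kappa_2=5$, and $5$ is also the exact threshold for $F^2_{(2)}$.
\end{itemize}
In particular, the threshold for arbitrary separated sets in $F_2^2$ is $5$, while for lattices it is $2$. The consequences for Gabor frames are stated in Corollary \ref{cor:gabor}. For $n\geq3$ our proof gives no numerical value for $\kappa_n$.

The starting point for \eqref{eq:kappa} is the idea of \cite{KS,KN}. Zeros of negative orientation are attracting fixed points of an antiholomorphic map, and by Fatou's theorem each of them attracts a critical point. For $n\geq3$ this map is multivalued, so a critical point has infinitely many forward orbits and Fatou's count breaks down. We restore the count by showing that, after a bounded number of steps, the relevant orbit follows a deterministic rule.

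Section \ref{sec:dyn} contains this dynamical argument. In Section \ref{sec:zeros} we count the zeros of polyanalytic polynomials and pass to entire functions without loss in the constant. Section \ref{sec:sampling} deals with Toeplitz operators, sampling and frames, and Section \ref{sec:disc} lists two remaining questions. Throughout, $B(a,r)$ is an open disc and $B_r:=B(0,r)$.

\section{Antiholomorphic correspondences}\label{sec:dyn}

\subsection{A normal family argument}

We call a function \emph{$p$-valent} if it takes no value at more than $p$ points. There is an absolute constant $c$ such that every holomorphic, zero-free and $p$-valent function $Y$ on a disc $B(s,1)$ satisfies
\begin{equation}\label{eq:bloch}
|Y'(s)/Y(s)|\leq cp.
\end{equation}
Indeed, the range of $\log Y$ contains no disc of radius greater than $\pi p$, so this follows from Bloch's theorem.

\begin{lemma}\label{lem:normal}
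For every $m\in\N$ there is a $k\in\N$ with the following property. Let $0<\lambda<1$ and let $Z$ be holomorphic on $B_{\lambda^{-k}}$. Assume that
\begin{enumerate}[(a)]
\item the functions $Z(t)$, $Z'(t)$ and $\lambda\overline{Z'(\lambda\overline t)}-Z'(t)$ have no zeros,
\item $Z$ is $m^{j+2}$-valent on $B_{\lambda^{-j}}$ for $j=0,\dots,k$.
\end{enumerate}
Then $(1-\lambda)|Z'(t)/Z(t)|\neq\frac14$ whenever $|t|=1$.
\end{lemma}

\begin{proof}
Suppose that there is a counterexample $(\lambda_k,Z_k,t_k)$ for every $k$. We pass to subsequences freely, so we may assume $\lambda_k\to\lambda\in[0,1]$ and $t_k\to t_*$. Put
\[
Y_k(s):=\frac{Z_k\big(t_k(1+(1-\lambda_k)s)\big)}{Z_k(t_k)}.
\]
Since $1+j(1-\lambda_k)\leq\lambda_k^{-j}$, the function $Y_k$ is zero-free and $m^{j+2}$-valent on $B_j$ for $j\leq k$. By \eqref{eq:bloch},
\[
|Y_k'(s)/Y_k(s)|\leq c\,m^{|s|+4},\qquad |s|\leq k-2.
\]
Moreover, $Y_k'/Y_k$ has no zeros and has modulus $\frac14$ at $0$. By the theorems of Montel and Hurwitz, it converges to a zero-free entire function of exponential type, that is, to $be^{as}$ with $b\neq0$. Hence $Y_k\to Y$ locally uniformly, where
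\[
Y(s)=\exp\Big(\frac ba(e^{as}-1)\Big)\ \text{ if }a\neq0,\qquad Y(s)=e^{bs}\ \text{ if }a=0.
\]
In both cases $Y$ is non-constant and periodic, so it is not finitely valent on any half-plane. On the other hand, the bounds in (b) pass to $Y$ by Hurwitz's theorem.

If $\lambda=1$, every compact subset of $\{\Re s<0\}$ eventually satisfies $|1+(1-\lambda_k)s|<1$. Then $Y$ is $m^2$-valent on this half-plane, a contradiction. If $\lambda=0$, the case $j=1$ of (b) shows that $Y$ is $m^3$-valent on $\C$, again a contradiction.

Now let $0<\lambda<1$. Then $Y$ is $m^{j+2}$-valent on $\{|1+(1-\lambda)s|<\lambda^{-j}\}$ for every $j$. By \eqref{eq:bloch}, $Y'/Y$ has polynomial growth, so $a=0$. Thus $Z_k(t)/Z_k(t_k)\to e^{\beta(t-t_*)}$ locally uniformly for some $\beta\neq0$. We may assume that $\overline{Z_k(t_k)}/Z_k(t_k)$ converges. Then
\[
\frac{\lambda_k\overline{Z_k'(\lambda_k\overline t)}}{Z_k'(t)}\longrightarrow Ae^{(\lambda\overline\beta-\beta)t}
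\]
locally uniformly, with $A\neq0$. Since $\lambda\overline\beta\neq\beta$, the limit is non-constant and takes the value $1$. By (a) the functions on the left omit $1$, which contradicts Hurwitz's theorem.
\end{proof}

\subsection{Counting attracting points}

Let $X$ be a compact connected Riemann surface of genus $\gamma$, and let $f,g$ be non-constant meromorphic functions on $X$. We call $a\in X$ \emph{attracting} if $f(a)=\overline{g(a)}\in\C$ and $|g'(a)|<|f'(a)|$ in a local coordinate.

\begin{theorem}\label{thm:fatou}
If $\deg f=m$ and $\deg g=N$, then there are at most $C_m(N+\gamma)$ attracting points, where $C_m$ depends only on $m$.
\end{theorem}

\begin{proof}
We may assume that $g-f$ is non-constant, as there are no attracting points otherwise. Let $\Vc\subseteq\C$ be the set of finite critical values of $f$. Let $S\subseteq X$ consist of $f^{-1}(\Vc\cup\{\infty\})$, the critical points of $g$, the critical points of $g-f$, and three further points. By the Riemann--Hurwitz formula, $\#S\leq C_m'(N+\gamma)$. Let $k$ be as in Lemma \ref{lem:normal}. We show that at most $m^{k+1}\#S$ attracting points lie outside $S$.

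\emph{Step 1: Straight orbits.} An \emph{orbit} is a sequence $(x_j)$ in $X\setminus S$ with $f(x_{j+1})=\overline{g(x_j)}$. Given $x_j$, there are at most $m$ possibilities for $x_{j+1}$. We call an orbit \emph{straight} if, for every $j$, the line segment from $f(x_j)$ to $f(x_{j+2})$ avoids $\Vc$, and its lift under $f$ starting at $x_j$ ends at $x_{j+2}$. Now $f(x_{j+2})$ is determined by $x_{j+1}$, and $f$ is a covering over $\C\setminus\Vc$. Therefore \emph{a straight orbit is determined by its first two terms}.

\emph{Step 2: Linearization.} Fix an attracting point $a\notin S$ and put $\lambda:=|g'(a)/f'(a)|\in(0,1)$. The antiholomorphic germ $T:=f^{-1}\circ\overline g$ fixes $a$, and $T^2$ has multiplier $\lambda^2$. By Koenigs' theorem there is a coordinate $t$ in which $T^2(t)=\lambda^2t$. As $T$ commutes with $T^2$, it is a multiple of $\overline t$ in this coordinate. After a rotation it equals $\tau(t):=\lambda\overline t$. We thus have a holomorphic map $\phi$, defined and injective near $0$, with $\phi(0)=a$ and
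\begin{equation}\label{eq:koenigs}
g(\phi(t))=\overline{Z(\lambda\overline t)},\qquad Z:=f\circ\phi.
\end{equation}
Let $B_R$ be the largest disc to which $\phi$ extends holomorphically with values in $X\setminus S$. Since $X\setminus S$ is hyperbolic, $R<\infty$. Equation \eqref{eq:koenigs} persists on $B_R$. For every $t\in B_R$, the sequence $(\phi(\tau^jt))_{j\geq0}$ is therefore an orbit converging to $a$. We call it the orbit of $t$.

The function $Z$ is holomorphic and omits $\Vc$. If $\phi'(t)=0$, then \eqref{eq:koenigs} gives $Z'(\tau t)=0$ and hence $\phi'(\tau t)=0$. Iterating contradicts $\phi'(0)\neq0$. So $\phi$ has no critical points, and by the definition of $S$,
\begin{equation}\label{eq:nonzero}
Z'(t)\neq0,\qquad \lambda\overline{Z'(\lambda\overline t)}-Z'(t)=((g-f)\circ\phi)'(t)\neq0\qquad(t\in B_R).
\end{equation}

The function $G(t):=\overline{Z(\lambda\overline t)}$ is holomorphic on $B_{R/\lambda}$. We claim that
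\begin{equation}\label{eq:hit}
G(t_0)\in g(S)\quad\text{for some }t_0\text{ with }|t_0|=R.
\end{equation}
Otherwise $G$ omits $g(S)$ on an annulus around the circle $|t|=R$. The map $g$ is a covering over $\Ch\setminus g(S)$, and $\phi$ lifts $G$ on the inner half of the annulus. This lift extends to the whole annulus with values outside $S$, contradicting the maximality of $R$.

\emph{Step 3: Orbits are straight after $k$ steps.} For $0\leq\rho<R$ put
\[
\ell(\rho):=(1-\lambda)\,\rho\,\max_{|t|\leq\rho}\ \max_{v\in\Vc}\Big|\frac{Z'(t)}{Z(t)-v}\Big|,
\]
with $\ell:=0$ if $\Vc$ is empty. This function is continuous and $\ell(0)=0$.

Suppose that $\ell(\rho)\leq\frac14$ and $|t|\leq\rho$. The image under $Z$ of the segment from $t$ to $\tau^2t=\lambda^2t$ has length at most $(1+\lambda)\ell(\rho)\leq\frac12$ in the metric $|\mathrm dz|/\dist(z,\Vc)$. Let $d:=\dist(Z(t),\Vc)$. A path that starts at $Z(t)$ and leaves $B(Z(t),d)$ has length at least $\int_0^d(d+r)^{-1}\dd r=\log2>\frac12$. So our path stays in this disc and is homotopic in $\C\setminus\Vc$ to the segment with the same endpoints. Its lift starting at $\phi(t)$ ends at $\phi(\tau^2t)$. Hence the orbit of every $t$ with $|t|\leq\rho$ is straight.

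Under the same assumption on $\rho$, let $t\in B_R$ with $|t|\leq\rho\lambda^{-j}$, and let $(x_i)$ be its orbit. Then $(x_i)_{i\geq j}$ is straight. So $x_j$ and $x_{j+1}$ determine all later terms, and these determine $t$ because $\phi$ is injective near $0$. Given $Z(t)=f(x_0)$, there are at most $m^{j+2}$ possibilities for $(x_0,\dots,x_{j+1})$. Thus
\begin{equation}\label{eq:valence}
Z\text{ is $m^{j+2}$-valent on }B_{\rho\lambda^{-j}}\cap B_R\qquad(j\geq0).
\end{equation}

We now claim that $\ell(\lambda^kR)\leq\frac14$. If not, then $\ell(\rho)=\frac14$ for some $\rho<\lambda^kR$. By the maximum principle, the maximum defining $\ell(\rho)$ is attained for some $v\in\Vc$ at a point of modulus $\rho$. In view of \eqref{eq:nonzero} and \eqref{eq:valence}, the function $t\mapsto Z(\rho t)-v$ contradicts Lemma \ref{lem:normal}.

\emph{Step 4: Conclusion.} With $t_0$ from \eqref{eq:hit}, put $x_j:=\phi(\tau^jt_0)$ for $j\geq1$. Then $\overline{f(x_1)}\in g(S)$. Hence $(x_1,\dots,x_{k+1})$ belongs to a set of at most $m^{k+1}\#S$ tuples, and this set does not depend on $a$. By Step 3 the orbit $(x_j)_{j\geq k}$ is straight. So the tuple determines $a=\lim_jx_j$.
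\end{proof}

\section{Zeros of polyanalytic functions}\label{sec:zeros}

From now on $m:=n-1$. Let $\Ec_n$ be the set of non-zero functions $\Psi(z,w)=\sum_{j=0}^mf_j(z)w^j$ with entire coefficients, with the topology of locally uniform convergence. For $\epsilon\in\C$ we write
\[
\Psi^\epsilon(z):=\Psi(z,\overline z+\epsilon).
\]
The functions $\Psi^0$ are exactly the non-zero polyanalytic functions of order at most $n$ on $\C$. Since $\overline\partial^{\,n}$ is elliptic, every such function $F$ satisfies
\begin{equation}\label{eq:interior}
|\partial^i\overline\partial^{\,j}F(z)|^2\leq C_{i,j,n}\int_{B(z,1)}|F(\xi)|^2\dd\xi.
\end{equation}

For a continuous function $F$ on an open set $U$, let $\iso(F,U)$ be the number of isolated zeros. Isolated zeros may disappear under perturbations, so we also need a stable count. Let $\st(F,U)$ be the supremum of the number of pairwise disjoint closed discs in $U$ on whose boundaries $F$ has no zeros and non-zero winding number. This quantity is lower semicontinuous in $F$ with respect to locally uniform convergence.

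\subsection{Polynomials}

\begin{lemma}\label{lem:average}
For $\Psi\in\Ec_n$ and open $U\subseteq\C$,
\[
\iso(\Psi^0,U)\leq\liminf_{\delta\to0}\frac1{\pi\delta^2}\int_{B_\delta}\st(\Psi^\epsilon,U)\dd\epsilon.
\]
\end{lemma}

\begin{proof}
The zeros of $\Psi^\epsilon$ correspond bijectively to the intersection points of the curve $\{\Psi=0\}$ with the real plane $\{w-\overline z=\epsilon\}$. By Sard's theorem, for almost every $\epsilon$ all of these are transversal intersections at smooth points of the curve. Near such a point, $\Psi$ is a unit times a power of a local defining function. So the zero is isolated and has non-zero winding number. For these $\epsilon$, therefore, $\st(\Psi^\epsilon,U)$ is the number of all zeros in $U$. It suffices to show that any neighbourhood of an isolated zero $z_0$ of $\Psi^0$ contains on average at least $1-o(1)$ zeros of $\Psi^\epsilon$.

Let $t\mapsto(z(t),w(t))$ be an injective parametrization of a branch of the curve, with $t=0$ corresponding to $(z_0,\overline{z_0})$. The harmonic function $\theta(t):=w(t)-\overline{z(t)}$ has an isolated zero at $0$. We count solutions of $\theta(t)=\epsilon$ in a small disc $|t|\leq r$. Write
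\[
\theta(t)=\alpha t^p+\beta\overline t^{\,p}+O(|t|^{p+1}),\qquad(\alpha,\beta)\neq(0,0),\quad p\geq1.
\]
If $|\alpha|\neq|\beta|$, the winding number is $\pm p$, and every small $\epsilon$ is attained.

Let $|\alpha|=|\beta|$. After rotating $\theta$ and $\epsilon$ and changing $t$ holomorphically, we have $\Re\theta=\Re t^p$ and $\Im\theta=O(|t|^{p+1})$. There are $2p$ points on $|t|=r$ with $\Re\theta=0$. Say $\Im\theta$ is positive at $p_+$ of them and negative at the other $p_-$. Fix real numbers $e_1,e_2\neq0$ and let $\epsilon=\delta(e_1+ie_2)$ with $\delta\downarrow0$. The level set $\{\Re t^p=\delta e_1,\ |t|\leq r\}$ consists of $p$ disjoint arcs. Cut each arc at its point nearest to $0$, where $\Im\theta=o(\delta)$. The outer ends of the resulting $2p$ arcs tend to the $2p$ points above. By the intermediate value theorem, $\theta=\epsilon$ has at least $p_+$ solutions if $e_2>0$, and at least $p_-$ if $e_2<0$. By Fatou's lemma the lower limit of the averages is at least $(p_++p_-)/2=p\geq1$.
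\end{proof}

Let $n\geq2$, $N\geq1$ and $P(z,w)=\sum_{j=0}^mp_j(z)w^j$ with $\deg p_j\leq N$. We call $P$ \emph{generic} if
\begin{itemize}
\item $p_m$ has $N$ simple roots, and the closure of $\{P=0\}$ in $\Ch\times\Ch$ is smooth and connected,
\item $0$ is a regular value of $P^0$, and no root of $p_m$ is a zero of $P^0$.
\end{itemize}
The first condition holds on an open dense set by Bertini's theorem. The second can then be achieved by adding a small constant. So generic polynomials are dense.

\begin{theorem}\label{thm:poly}
We have $\kappa_n<\infty$ for every $n$. Moreover, every polynomial $P\in\Ec_n$ of degree at most $N$ in $z$ satisfies
\begin{equation}\label{eq:st}
\st(P^\epsilon,\C)\leq M_n(N)\leq\kappa_n(N+n)\qquad(\epsilon\in\C),
\end{equation}
and for $n\geq2$ the number $M_n(N)$ is attained by a generic polynomial.
\end{theorem}

\begin{proof}
For $n=1$ we have $M_1(N)=N$ and $\kappa_1=1$, and \eqref{eq:st} is clear. Let $n\geq2$ and let $P$ be generic. At infinity $P^0$ is asymptotic to a non-zero multiple of $z^N\overline z^{\,m}$. So it has finitely many zeros, each of winding number $\pm1$, and these winding numbers add up to $N-m$.

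The closure $X$ of $\{P=0\}$ has genus $(N-1)(m-1)$. The functions $f=z$ and $g=w$ on $X$ have degrees $m$ and $N$. At a zero of winding number $-1$ we have $|\partial_zP|<|\partial_wP|$, so the corresponding point of $X$ is attracting. By Theorem \ref{thm:fatou}, the number of zeros of $P^0$ is at most
\[
N-m+2C_m\big(N+(N-1)(m-1)\big)\leq(1+2mC_m)N.
\]

Let $M'$ be the largest number of zeros of $P^0$ for generic $P$. By density and lower semicontinuity, $\st(P^0,\C)\leq M'$ for all $P$. Applying this to $P(z,w+\epsilon)$ gives $\st(P^\epsilon,\C)\leq M'$. Lemma \ref{lem:average} now yields $\iso(P^0,\C)\leq M'$. Hence $M_n(N)=M'$, and all assertions follow.
\end{proof}

A harmonic polynomial $p+\overline q$ with $\deg p>\deg q$ has only finitely many zeros \cite{Wil}. We therefore obtain:

\begin{corollary}\label{cor:wil}
If $\deg p=N>m=\deg q$, then $p+\overline q$ has at most $\kappa_{m+1}(N+m+1)$ zeros.
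\end{corollary}

\subsection{Entire functions}

We first check that curves of zeros do not contribute to the density. That such curves are algebraic is classical (see \cite{Balk}). We include the argument because we need a uniform bound.

\begin{lemma}\label{lem:curves}
Let $\Psi\in\Ec_n$ and $L\geq1$. An $\eta$-separated set of non-isolated zeros of $\Psi^0$ has at most $C_{n,\eta}L$ points in $Q_L$.
\end{lemma}

\begin{proof}
Dividing by an entire function, we may assume that the coefficients of $\Psi$ have no common zero. Then $\{\Psi=0\}$ meets each line $z=\mathrm{const}$ in at most $m$ points.

If $z_0$ is a non-isolated zero, some irreducible component $\mathcal Y$ of this curve contains a sequence of distinct points $(z,\overline z)$ converging to $(z_0,\overline{z_0})$. Distinct irreducible curves intersect discretely, so $\mathcal Y$ is invariant under $(z,w)\mapsto(\overline w,\overline z)$. Hence it also meets each line $w=\mathrm{const}$ in at most $m$ points.

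Consider the normalization of the closure of $\mathcal Y$ in $\C\times\Ch$. On it, $z$ is a proper map onto $\C$, and $w$ is a meromorphic function of bounded valence. Choose $w_0\in\C$ with the largest number of preimages. Since $w$ is open, it omits a neighbourhood of $w_0$ outside a compact set. The elementary symmetric functions of the values of $1/(w-w_0)$ on the fibres of $z$ are thus meromorphic on $\C$ and bounded near infinity. So they are rational, and $\mathcal Y$ is algebraic.

The union of all such components is invariant as well, so it has degree at most $m$ in each variable. Hence the non-isolated zeros lie in the zero set of a non-zero real polynomial of degree at most $2m$. This set has a bounded number of connected components and meets a generic line in at most $2m$ points. Within $Q_L$ it therefore meets at most $C_{n,\eta}L$ cells of a generic square grid of mesh $\eta/2$. Each cell contains at most one point of an $\eta$-separated set.
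\end{proof}

The next theorem takes the place of Jensen's formula.

\begin{theorem}\label{thm:unique}
Let $F\not\equiv0$ be polyanalytic of order at most $n$ on $\C$, with $\log|F(z)|\leq(\frac12+o(1))|z|^2$ as $z\to\infty$. If $F$ vanishes on a separated set $\Lambda$, then $D^-(\Lambda)\leq\kappa_n$.
\end{theorem}

\begin{proof}
Let $\Lambda$ be $\eta$-separated. Write $F=\Phi^0$ with $\Phi=\sum_jf_j(z)w^j$, let $\mathbf f:=(f_0,\dots,f_m)$, and put
\[
u(z):=\max_{w\in\C}\big(\log|\Phi(z,w)|-|w-\overline z|^2\big),\qquad v(z):=\log\|\mathbf f(z)\|.
\]
The number $e^{u(z)}$ is a fixed norm of the polynomial $\xi\mapsto\Phi(z,\overline z+\xi)$, whose coefficients are $\overline\partial^{\,j}F(z)/j!$. So $e^u$ is continuous, and with \eqref{eq:interior} we get
\begin{equation}\label{eq:uv}
v(z)\leq u(z)+m\log(1+|z|)+C\leq\big(\tfrac12+o(1)\big)|z|^2.
\end{equation}
The function $v$ is subharmonic. So is $u+|z|^2$, because $|z|^2-|w-\overline z|^2$ is harmonic in $z$. Let $\nu$ be the Riesz measure of $u+|z|^2$. Jensen's formula for subharmonic functions gives $\nu(B_r)\leq C_0r^2$ for $r\geq1$.

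Fix $D<D^-(\Lambda)$. Let $L\geq1$ be so large that every translate of $Q:=Q_L$ contains at least $DL^2/\pi$ points of $\Lambda$. Let $K>4C_0$ be large.

\emph{Step 1: A compact family of translates.} Call $a\in L\Z^2$ \emph{good} if $\nu(B(a,r))\leq Kr^2$ for all $r\geq L$. If $R\geq L$ and $|a|\leq R$, this inequality can only fail for $r<R$. By Vitali's lemma, the points $a$ with $|a|\leq R$ that are not good are covered by the triples of disjoint discs $B(a_i,r_i)\subseteq B_{2R}$, where $r_i\geq L$ and $K\sum r_i^2\leq4C_0R^2$. Hence the set $\mathcal G_R$ of good points with $|a|\leq R-3\sqrt R$ satisfies
\begin{equation}\label{eq:good}
\#\mathcal G_R\geq\Big(1-\frac{C_1}K-o(1)\Big)\frac{\pi R^2}{L^2}\qquad(R\to\infty),
\end{equation}
with $C_1$ independent of $K$ and $L$. We assume $K>C_1$.

For good $a$ let $\nu_a:=\nu(a+\cdot)$. With $E_2(\xi):=(1-\xi)e^{\xi+\xi^2/2}$, put
\[
U_a(z):=\int_{|\xi|<1}\log|z-\xi|\dd\nu_a(\xi)+\int_{|\xi|\geq1}\log|E_2(z/\xi)|\dd\nu_a(\xi).
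\]
Since $\nu_a(B_r)\leq KL^2r^2$ for $r\geq1$, these potentials are locally bounded above, uniformly in $a$. Each has mean zero on the unit circle. There is an entire function $H_a$ with $u(a+z)+|z|^2=U_a(z)+\Re H_a(z)$. The functions
\[
\Psi_a(z,w):=e^{-H_a(z)}\Phi(a+z,\overline a+w)
\]
then satisfy $\max_w|\Psi_a(z,w)|e^{-|w-\overline z|^2}=e^{U_a(z)-|z|^2}$. So they are locally uniformly bounded and do not accumulate at $0$. Their closure $\Kc$ is a compact subset of $\Ec_n$.

For every $\Psi\in\Kc$, the function $\Psi^0$ vanishes on an $\eta$-separated set of at least $DL^2/\pi$ points of $Q$, because this property passes to limits. Discarding points on $\partial Q$ and using Lemma \ref{lem:curves}, we get
\begin{equation}\label{eq:many}
\iso(\Psi^0,Q^\circ)\geq DL^2/\pi-C_2L\qquad(\Psi\in\Kc),
\end{equation}
where $C_2$ depends only on $n$ and $\eta$.

\emph{Step 2: Polynomial approximation.} Let $b(R)$ be the Riesz mass of $v$ in $B_R$. By Jensen's formula and \eqref{eq:uv}, $\int_1^Rb(r)r^{-1}\dd r\leq(\frac12+o(1))R^2$. So $b(R)\leq(1+o(1))R^2$ along a sequence $R\to\infty$, to which we restrict from now on.

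On $B_R$ write $v=U+\Re H$, where $H$ is holomorphic and $U$ is the logarithmic potential of the Riesz measure of $v$ restricted to $B_R$. Choose $\chi\in C_c^\infty(B_R)$ with $\chi=1$ on $B_{R-\sqrt R}$ and $|\overline\partial\chi|\leq1$. The weight
\[
\varphi(z):=U(z)+R\log^+\frac{|z|}{R-2\sqrt R}
\]
is subharmonic on $\C$, and $\varphi\geq U+\sqrt R$ on the support of $\overline\partial\chi$.

H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} states that $\overline\partial q=h$ has a solution with $\int|q|^2e^{-2\varphi}(1+|z|^2)^{-2}\leq\int|h|^2e^{-2\varphi}$, provided the right side is finite. Since $\|e^{-H}\mathbf f\|=e^U$, we obtain $\mathbf q$ with $\overline\partial\mathbf q=e^{-H}\mathbf f\,\overline\partial\chi$ and
\[
\int_\C\|\mathbf q\|^2e^{-2\varphi}(1+|z|^2)^{-2}\dd z\leq\pi R^2e^{-2\sqrt R}.
\]
The function $\mathbf p:=\chi e^{-H}\mathbf f-\mathbf q$ is entire. As $\varphi(z)\leq(b(R)+R)\log|z|+O(1)$ at infinity, its components $p_j$ are polynomials of degree at most $b(R)+R+1\leq(1+o(1))R^2$. Furthermore,
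\begin{equation}\label{eq:approx}
\int_{B_{R-2\sqrt R}}\|e^H\mathbf p-\mathbf f\|^2e^{-2v}\dd z\leq CR^6e^{-2\sqrt R}.
\end{equation}
Let $P:=\sum_jp_j(z)w^j$, which is non-zero for large $R$. For $a\in\mathcal G_R$ and $|z|<\sqrt R$ put
\[
\Pi_a(z,w):=e^{H(a+z)-H_a(z)}P(a+z,\overline a+w).
\]
On any fixed compact subset of $\C^2$, \eqref{eq:uv} and the upper bound for $U_a$ give
\[
|\Pi_a(z,w)-\Psi_a(z,w)|\leq CR^{2m}\big(\|e^H\mathbf p-\mathbf f\|e^{-v}\big)(a+z).
\]
By \eqref{eq:approx} and the mean value inequality, $\Pi_a-\Psi_a\to0$ locally uniformly as $R\to\infty$, uniformly in $a\in\mathcal G_R$.

\emph{Step 3: Counting.} Fix $\epsilon\in\C$. The squares $a+Q^\circ$ are disjoint, and $\Pi_a^\epsilon$ is a zero-free holomorphic multiple of $P^\epsilon(a+\cdot)$. So \eqref{eq:st} gives
\[
\sum_{a\in\mathcal G_R}\st(\Pi_a^\epsilon,Q^\circ)\leq\st(P^\epsilon,\C)\leq(\kappa_n+o(1))R^2.
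\]
Along a subsequence that does not depend on $\epsilon$, the measures $(\#\mathcal G_R)^{-1}\sum_{a\in\mathcal G_R}\delta_{\Psi_a}$ converge weakly to a probability measure $\mathbb P$ on $\Kc$. By Step 2, the empirical measures of the functions $\Pi_a^\epsilon\in C(Q)$ converge weakly to the image of $\mathbb P$ under $\Psi\mapsto\Psi^\epsilon|_Q$. Lower semicontinuity and \eqref{eq:good} yield
\[
\int_\Kc\st(\Psi^\epsilon,Q^\circ)\dd\mathbb P(\Psi)\leq\frac{\kappa_nL^2}{\pi(1-C_1/K)}\qquad\text{for every }\epsilon\in\C.
\]
Now average over $\epsilon\in B_\delta$ and let $\delta\to0$. By Fatou's lemma, Lemma \ref{lem:average} and \eqref{eq:many},
\[
\frac{DL^2}\pi-C_2L\leq\frac{\kappa_nL^2}{\pi(1-C_1/K)}.
\]
Letting $K\to\infty$ and then $L\to\infty$ gives $D\leq\kappa_n$.
\end{proof}

\section{Toeplitz operators and sampling}\label{sec:sampling}

The Weyl operators $W_aF(z)=e^{z\overline a-|a|^2/2}F(z-a)$ act unitarily on $F_n^2$ and translate $|F|^2e^{-|z|^2}$ by $a$. Together with \eqref{eq:interior} at the origin, this gives $|F(z)|^2e^{-|z|^2}\leq C\int_{B(z,1)}|F|^2\dd\mu$. Hence every positive Borel measure $\nu$ with $\sup_z\nu(B(z,1))<\infty$ defines a bounded Toeplitz operator on $F_n^2$ by
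\[
\langle T_{\nu,n}F,F\rangle=\frac1\pi\int_\C|F(z)|^2e^{-|z|^2}\dd\nu(z).
\]
In the notation of \cite{FH}, this is the convolution $\frac n\pi\,\nu\ast(k_{0,n}\otimes k_{0,n})$. We pass from uniqueness to invertibility by Beurling's method of weak limits; see \cite{GOR} for its use in Gabor analysis.

\begin{theorem}\label{thm:sampling}
Let $\Lambda$ be $\eta$-separated with $D^-(\Lambda)>\kappa_n$. If $\nu$ is as above and $\inf_{\lambda\in\Lambda}\nu(B(\lambda,\eta/3))>0$, then $T_{\nu,n}$ is invertible. In particular, $\Lambda$ is sampling for $F_n^2$.
\end{theorem}

\begin{proof}
Otherwise there are unit vectors $F_l\in F_n^2$, $l\in\N$, such that the measures
\[
\mathrm d\beta_l:=|F_l|^2\big(\mathrm d\mu+l\,e^{-|z|^2}\mathrm d\nu\big)
\]
have mass at most $2$. Let $\omega(z):=(1+|z|)^{-3}$. There is a point $a_l$ with
\[
\int_\C\omega(z-a_l)\dd\beta_l(z)\leq\|\omega\|_1\int_{B(a_l,1)}|F_l|^2\dd\mu.
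\]
Indeed, as functions of $a_l$, the left side has integral at most $2\|\omega\|_1$ and the right side has integral $\pi\|\omega\|_1$. Let $G_l$ be a multiple of $W_{-a_l}F_l$ with $\int_{B_1}|G_l|^2\dd\mu=1$, and let $\nu_l:=\nu(a_l+\cdot)$. Then
\begin{equation}\label{eq:limit}
\int_\C\omega|G_l|^2\dd\mu\leq\|\omega\|_1,\qquad\int_\C\omega|G_l|^2e^{-|z|^2}\dd\nu_l\leq\frac{\|\omega\|_1}l.
\end{equation}
By \eqref{eq:interior}, a subsequence converges locally uniformly to a polyanalytic function $G\not\equiv0$ of order at most $n$, with $\log|G(z)|\leq\frac12|z|^2+O(|z|)$ at infinity.

We may also assume that $\Lambda-a_l$ converges locally to a set $\Lambda'$. This set is $\eta$-separated and $D^-(\Lambda')\geq D^-(\Lambda)$. By the second inequality in \eqref{eq:limit}, $G$ has a zero within distance $\eta/3$ of each point of $\Lambda'$. Choosing one zero for each point gives an $\eta/3$-separated set of lower density greater than $\kappa_n$. This contradicts Theorem \ref{thm:unique}.
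\end{proof}

To see that the constant is optimal, we use periodic zero sets.

\begin{lemma}\label{lem:periodic}
Let $F\not\equiv0$ be polyanalytic of order at most $n$, and assume that $A(z):=|F(z)|e^{-|z|^2/2}$ is doubly periodic. If $F$ vanishes on a separated set $\Lambda$, then $\Lambda$ is not sampling for $F_n^2$.
\end{lemma}

\begin{proof}
For $0<r<1$ put $F_r(z):=F(rz)$. Then $|F_r(z)|e^{-|z|^2/2}=A(rz)e^{-(1-r^2)|z|^2/2}$. So $F_r\in F_n^2$ and $\|F_r\|\to\infty$ as $r\to1$. Since $A$ is Lipschitz and vanishes on $\Lambda$,
\[
\sum_{\lambda\in\Lambda}|F_r(\lambda)|^2e^{-|\lambda|^2}\leq C(1-r)^2\sum_{\lambda\in\Lambda}|\lambda|^2e^{-(1-r^2)|\lambda|^2}=O(1).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:sharp}
\begin{enumerate}[(1)]
\item For every $D<\kappa_n$ there is a separated set $\Lambda$ with $D^-(\Lambda)>D$ that is not sampling for $F_n^2$.
\item We have $\kappa_2=5$, and there is a separated set of density $5$ that is not sampling for $F^2_{(2)}$.
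\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Gamma$ be a hexagonal lattice of covolume $\pi$, with Weierstrass functions $\sigma$ and $\zeta=\sigma'/\sigma$. Legendre's relation and the rotational symmetry give $\zeta(z+\gamma)=\zeta(z)+\overline\gamma$ for $\gamma\in\Gamma$. Hence $|\sigma(z)|e^{-|z|^2/2}$ and $\vartheta(z):=\overline z-\zeta(z)$ are $\Gamma$-periodic.

If $\xi^6=1$, then $\vartheta(\xi z)=\overline\xi\vartheta(z)$. So $\vartheta$ vanishes at the three points of order two in $\C/\Gamma$, and at the two non-zero points $\pm z_0$ fixed by the rotation of order three. The same symmetry removes the term linear in $z$ from the expansion at $z_0$:
\begin{equation}\label{eq:theta}
\vartheta(z_0+z)=\overline z+O(|z|^2).
\end{equation}

(1) For $n=1$, apply Lemma \ref{lem:periodic} to $\sigma$ and $\Gamma$. For $n\geq2$, choose $N$ with $M_n(N)/(N+n)>D$, and a generic $P$ such that $P^0$ has $M_n(N)$ zeros. Let $b_1,\dots,b_N$ be the roots of $p_m$ and expand
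\[
\frac{p_j(z)}{p_m(z)}=c_j+\sum_{l=1}^N\frac{c_{jl}}{z-b_l}.
\]
For small $\delta>0$ consider the $\Gamma$-periodic function
\[
E_\delta(z):=\sum_{j=0}^m\Big(c_j+\delta\sum_{l=1}^Nc_{jl}\big(\zeta(z-\delta b_l)-\zeta(z+z_0)\big)\Big)\Big(\frac{\vartheta(z_0+z)}\delta\Big)^j.
\]
By \eqref{eq:theta}, $E_\delta(\delta z)\to P^0(z)/p_m(z)$ locally uniformly away from the $b_l$ as $\delta\to0$. The zeros of $P^0$ differ from the $b_l$ and have winding number $\pm1$. So for small $\delta$, the function $E_\delta$ has at least $M_n(N)$ zeros modulo $\Gamma$.

As a polynomial in $\overline z$, the function $E_\delta$ has meromorphic coefficients. Their poles are at most simple on $\delta b_l+\Gamma$ and of order at most $n$ on $-z_0+\Gamma$. Therefore
\[
F:=E_\delta\cdot(W_{-z_0}\sigma)^n\prod_{l=1}^NW_{\delta b_l}\sigma
\]
is polyanalytic of order at most $n$ on $\C$, and $|F(z)|e^{-(N+n)|z|^2/2}$ is $\Gamma$-periodic. The function $F(z/\sqrt{N+n})$ vanishes on a periodic separated set of density $M_n(N)/(N+n)$, and Lemma \ref{lem:periodic} applies.

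(2) By the theorem of Khavinson and Neumann \cite{KN}, the equation $\overline z=h(z)$ has at most $5d-5$ solutions if $h$ is rational of degree $d\geq2$. For $d\leq1$ it has at most two isolated solutions. A common factor of $p_0$ and $p_1$ contributes at most its degree to the number of isolated zeros of $p_0+\overline zp_1$. Hence $M_2(N)\leq5N+2$, and $\kappa_2\leq5$.

Let $\Lambda$ be the union of the five cosets of $\Gamma$ on which $\vartheta$ was seen to vanish. It has density $5$, and Lemma \ref{lem:periodic} applies to $F:=\sigma\vartheta=\overline z\sigma-\sigma'$. The operator $\overline z-\partial$ maps $F_1^2$ onto $F^2_{(2)}$ (see \cite[Section 3]{FH}). So $F^2_{(2)}$ contains the functions
\[
(\overline z-\partial)\big[\sigma(rz)\big]=rF(rz)+(1-r^2)\,\overline z\,\sigma(rz),\qquad 0<r<1.
\]
The norm and the sampling sum of the last term stay bounded as $r\to1$. The proof of Lemma \ref{lem:periodic} therefore shows that $\Lambda$ is not sampling for $F^2_{(2)}$. By Theorem \ref{thm:sampling}, this also gives $\kappa_2\geq5$.
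\end{proof}

The five points used in (2) are well known. They are the critical points of the Green function of the hexagonal torus \cite{LW}, studied by antiholomorphic dynamics in \cite{BE}. Periodic zero sets were used as obstructions to Hermite frames in \cite{Fau}. The new information is that no separated set, periodic or not, gives an obstruction of larger density.

For the last statement, the density of $\Lambda\subseteq\R^2$ is the usual lower Beurling density, counted per unit area.

\begin{corollary}\label{cor:gabor}
Let $g(t)=p(t)e^{-\pi t^2}$, where $p\neq0$ is a polynomial of degree less than $n$. For every separated set $\Lambda\subseteq\R^2$ of density greater than $\kappa_n$, the system
\[
\{e^{2\pi i\xi t}g(t-x):(x,\xi)\in\Lambda\}
\]
is a frame for $L^2(\R)$. For $g(t)=te^{-\pi t^2}$, density greater than $5$ is sufficient, and density equal to $5$ is not.
\end{corollary}

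\begin{proof}
Use the variable $z=\sqrt\pi(x-i\xi)$, which turns the density into $D^-$. Up to the factor $e^{-|z|^2/2}$ and a phase independent of the window, the Gabor transform with window $h_{k-1}$ is a unitary map from $L^2(\R)$ onto $F^2_{(k)}$ \cite{Abreu}. The transform with window $g$ is thus a non-zero multiple of an isometry into $F_n^2$. Now apply Theorems \ref{thm:sampling} and \ref{thm:sharp}.
\end{proof}

\section{Discussion}\label{sec:disc}

The lattice theorem of \cite{GL} and Theorem \ref{thm:sampling} imply $\kappa_n\geq n$. In the other direction we have no explicit estimate for $n\geq3$, because the integer $k$ in Lemma \ref{lem:normal} comes from a compactness argument. For the same reason, Corollary \ref{cor:wil} confirms the order of growth in $N$ predicted in \cite{LLL,Wil}, but not the specific bound proposed in \cite{LLL}.

\begin{question}
Is $\kappa_n=O(n)$? What is $\kappa_3$?
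\end{question}

Theorem \ref{thm:sampling} also shows that each true polyanalytic Fock space $F^2_{(n)}$ has a finite critical density, which is at most $\kappa_n$. The two numbers agree for $n=1$ and $n=2$. For larger $n$, the functions constructed in Theorem \ref{thm:sharp}(1) need not belong to a single Landau level.

\begin{question}
Is $\kappa_n$ the critical density of $F^2_{(n)}$ for every $n$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Abreu}
L.~D. Abreu. Sampling and interpolation in Bargmann--Fock spaces of polyanalytic functions. \emph{Appl. Comput. Harmon. Anal.}, 29:287--302, 2010.

\bibitem{Balk}
M.~B. Balk. \emph{Polyanalytic functions}. Akademie-Verlag, Berlin, 1991.

\bibitem{BE}
W.~Bergweiler and A.~Eremenko. Green's function and anti-holomorphic dynamics on a torus. \emph{Proc. Amer. Math. Soc.}, 144:2911--2922, 2016.

\bibitem{Fau}
M.~Faulhuber. Gabor systems with Hermite functions of order $n$ and oversampling greater than $n+1$ which are not frames. arXiv preprint.

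\bibitem{FG}
H.~G. Feichtinger and K.~Gr\"ochenig. Banach spaces related to integrable group representations and their atomic decompositions, I. \emph{J. Funct. Anal.}, 86:307--340, 1989.

\bibitem{FH}
R.~Fulsche and R.~Hagger. Quantum harmonic analysis for polyanalytic Fock spaces. arXiv preprint, 2023.

\bibitem{GL}
K.~Gr\"ochenig and Y.~Lyubarskii. Gabor (super)frames with Hermite functions. \emph{Math. Ann.}, 345:267--286, 2009.

\bibitem{GOR}
K.~Gr\"ochenig, J.~Ortega-Cerd\`a, and J.~L. Romero. Deformation of Gabor systems. \emph{Adv. Math.}, 277:388--425, 2015.

\bibitem{Hor}
L.~H\"ormander. \emph{An introduction to complex analysis in several variables}. North-Holland, 3rd edition, 1990.

\bibitem{KN}
D.~Khavinson and G.~Neumann. On the number of zeros of certain rational harmonic functions. \emph{Proc. Amer. Math. Soc.}, 134:1077--1085, 2006.

\bibitem{KS}
D.~Khavinson and G.~\'Swi\k{a}tek. On the number of zeros of certain harmonic polynomials. \emph{Proc. Amer. Math. Soc.}, 131:409--414, 2003.

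\bibitem{LLL}
S.-Y. Lee, A.~Lerario, and E.~Lundberg. Remarks on Wilmshurst's theorem. \emph{Indiana Univ. Math. J.}, 64:1153--1167, 2015.

\bibitem{LW}
C.-S. Lin and C.-L. Wang. Elliptic functions, Green functions and the mean field equations on tori. \emph{Ann. of Math.}, 172:911--954, 2010.

\bibitem{Lun}
E.~Lundberg. The valence of harmonic polynomials viewed through the probabilistic lens. \emph{Proc. Amer. Math. Soc.}, 151:2963--2973, 2023.

\bibitem{Lyu}
Y.~Lyubarskii. Frames in the Bargmann space of entire functions. In \emph{Entire and subharmonic functions}, Adv. Soviet Math. 11, pages 167--180. Amer. Math. Soc., 1992.

\bibitem{Seip}
K.~Seip. Density theorems for sampling and interpolation in the Bargmann--Fock space I. \emph{J. Reine Angew. Math.}, 429:91--106, 1992.

\bibitem{SW}
K.~Seip and R.~Wallst\'en. Density theorems for sampling and interpolation in the Bargmann--Fock space II. \emph{J. Reine Angew. Math.}, 429:107--113, 1992.

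\bibitem{Wil}
A.~S. Wilmshurst. The valence of harmonic polynomials. \emph{Proc. Amer. Math. Soc.}, 126:2077--2081, 1998.

\end{thebibliography}
\end{document}
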